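\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\p{\partial}
\newcommand\ve{\varepsilon}
\newcommand\cB{{\cal B}}
\newcommand\cE{{\cal E}}
\newcommand\cF{{\cal F}}
\newcommand\cN{{\cal N}}
\newcommand\cP{{\cal P}}
\newcommand\cS{{\cal S}}
\newcommand\cX{{\cal X}}
\newcommand\op[1]{\mathop{\rm #1}\nolimits}
\newcommand\qed{\hfill$\square$}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{rk}{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\qed\par\vspace{4pt}}

\begin{document}

\title{{\bf Pseudoholomorphic foliations \\
of tame almost complex four-tori}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
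We prove that every almost complex structure on $T^4$ tamed by a
constant symplectic form admits a Lipschitz foliation by entire
pseudoholomorphic curves. Such a foliation exists for every primitive
class in $H_1(T^4;\Z)$, and its leaves are cylinders or tori carrying
this class. No smallness or Diophantine condition is imposed. As an
application we show that the Kobayashi pseudodistance of the structure
vanishes identically.\footnote{MSC-2020 numbers: 32Q65, 53C12; 32Q45,
30C62, 55M20.}
\end{abstract}

\section*{Introduction}

This paper is about foliations of the torus $T^4=\R^4/\Z^4$ by
pseudoholomorphic curves (PH-curves). Let $J$ be a smooth almost complex
structure on $T^4$. We assume that it is {\it tamed\/} by a symplectic
form $\omega$ with constant coefficients: $\omega(X,JX)>0$ for $X\ne0$.
If $J$ itself is constant, then every vector $e$ spans a complex line,
and the lines parallel to it foliate the torus. For $e\in\Z^4$ their
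images are cylinders or tori.

We show that this picture survives all tame deformations. For every $J$
as above and every primitive $e\in\Z^4$ the whole torus is foliated by
entire $J$-holomorphic curves, each of which closes up along $e$. The
tangent plane field of the foliation is Lipschitz (Theorem \ref{main}).

The persistence problem for PH-foliations is due to Moser \cite{Mo}. He
proved a KAM theorem: foliations of $T^{2n}$ with Diophantine slopes
survive small perturbations of a constant structure. Foliations by
closed curves do not survive, since for a generic structure each class
contains only finitely many PH-tori (Kuksin \cite{Ku}). For an arbitrary
tame structure Bangert \cite{B} proved the existence of one entire
curve. His theorem was reproved and extended to other manifolds in
\cite{KO,LW,Ca,N}. These works produce individual curves, with no
control of their intersections. To our knowledge no PH-foliation was
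known to exist for a general tame structure.

Cylinders enter the subject through a question of Arnold
(\cite{A}, 1993-25) on neighborhoods of PH-tori. Kruglikov \cite{K1,K2}
showed that Arnold's normal form has no direct almost complex analog. He
conjectured that it should be replaced by a foliation of the
neighborhood by PH-cylinders, to be constructed by Moser's method. Our
theorem is the global counterpart of this proposal. It shows that
cylinders are also the right leaves in Moser's problem, even far from
the range of perturbation theory.

The difficulty is periodicity. One can cap off a long piece of an
infinite cyclic cover of $T^4$ and foliate it by spheres, following
Gromov \cite{Gr}; this is done near a torus in \cite{K1}. But the
resulting foliation has no reason to descend to $T^4$. We therefore
make the caps depend on finitely many leaves of the foliation itself,
shifted by one period. At a fixed point of this construction the chosen
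leaves cannot cross their translates. A degree argument gives a fixed
point, and then the number of chosen leaves is sent to infinity.

The solution of the capped problem follows Chirka's proof \cite{Ch} of
S\l odkowski's theorem on holomorphic motions. Related objects in
surface dynamics, which also rest on positivity of linking, are the
invariant tori of Le Calvez \cite{LC} and the finite energy foliations
of Bramham \cite{Br}.

Dimension four is used throughout, via positivity of intersections (in
higher dimensions even foliations by spheres can break, see \cite{HB}).
We do not treat directions that contain no lattice vector, and we do not
claim that the foliations are unique or smooth.

Appendix \ref{A} collects the facts on Beltrami equations that we need.
In appendix \ref{B} we adapt to PH-foliations an approximation theorem
known in the integrable case \cite{Du,FWW}.

\section{Pseudoholomorphic cylinders}\label{s1}

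Structures on $T^4$ are lifted to $\R^4$ without change of notation. Fix
a primitive vector $e\in\Z^4$ and write $\zeta=s+it\in\C$.

\begin{dfn}
A {\em $J$-cylinder\/} is a $J$-holomorphic map $u:\C\to\R^4$ such that
$$
u(\zeta+i)=u(\zeta)+e,\qquad
\int_{-r}^r\!\int_0^1|du|^2\,dt\,ds=O(r)\quad(r\to\infty).
$$
A {\em cylindrical foliation\/} is a $\Z^4$-invariant partition of
$\R^4$ into images of $J$-cylinders that are injective immersions.
\end{dfn}

\begin{theorem}\label{main}
Let $J$ be a smooth almost complex structure on $T^4$ tamed by a
constant symplectic form, and let $e\in\Z^4$ be primitive. Then $J$ has
a cylindrical foliation. Its leaves are properly embedded in $\R^4$,
they are the orbits of a continuous action of $\C$, and their tangent
plane field is Lipschitz.
\end{theorem}

The foliation descends to $T^4$, where each leaf is a cylinder or a
torus containing loops of class $e$. Existence is proved in
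\S\ref{s5} and the Lipschitz property in \S\ref{s6}.

\vspace{4pt}
{\bf Coordinates and the deformation.}
Taming is an open condition, so we may assume that $\omega$ is rational.
Rescale it so that the linear function $x=\omega(\cdot,e)$ maps $\Z^4$
onto $\Z$. Choose a basis $\tau,e,v_1,v_2$ of $\Z^4$ with $x(\tau)=1$,
$x(v_j)=0$, $\omega(v_1,v_2)>0$. Let $(x,y,w_0)\in\R\times\R\times\C$ be
the dual coordinates and put $z_0=x+iy$.

The $\omega$-orthogonal complement $P_0$ of $\langle v_1,v_2\rangle$ is
spanned by $e$ and a vector $X_0=\tau+v$ with
$v\in\langle v_1,v_2\rangle=\C$. The constant structure $J_0X_0=e$,
$J_0v_1=v_2$ is tamed by $\omega$. Choose a smooth path $J_\lambda$,
$\lambda\in[0,1]$, of $\omega$-tame structures with $J_1=J$ and
$J_\lambda=J_0$ for small $\lambda$. The letter $C$ denotes constants
independent of $\lambda$.

\begin{lem}\label{est}
Every $J_\lambda$-cylinder satisfies $|du|\le C$, and its higher
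derivatives are uniformly bounded as well. Moreover
\begin{equation}\label{drift}
x(u(\zeta))-x(u(\zeta'))\ge\frac{s-s'}C-C\quad\text{for } s\ge s',
\end{equation}
and $|u(\zeta)-u(\zeta')|\ge|\zeta-\zeta'|/C-C$.
\end{lem}

\begin{proof}
Write $u=te+m(s)+g(s,t)$, where $g$ is periodic in $t$ with zero mean.
Put
$$
E(s)=\int_0^1|u_t|^2dt\ge|e|^2,\qquad
a(s)=x(m(s))+\frac12\int_0^1\omega(g,g_t)\,dt.
$$
Then $a'=\int_0^1\omega(u_s,u_t)\,dt$, so $E/C\le a'\le CE$ by tameness.
Also $|m'|\le C\sqrt E$, and $|a-x(m)|\le CE$ by Wirtinger's inequality.
Hence $A(r)=a(s_0+r)-a(s_0-r)$ satisfies $A\le C\sqrt{rA}+CA'$, and so
\begin{equation}\label{growth}
A\le C_1(r+A').
\end{equation}
This gives $(e^{-r/C_1}A)'\ge-re^{-r/C_1}$. Since $A=O(r)$, integration
over $[1,\infty)$ yields $A(1)\le C$, uniformly in $s_0$.

Thus the energy on unit squares is bounded. The torus contains no
PH-spheres, so there is no bubbling and all derivatives are bounded
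(\cite{MS}, Ch.~4). Now $g$ and $a-x(m)$ are bounded and $a'\ge1/C$,
which proves (\ref{drift}). The last inequality follows from
(\ref{drift}) together with
$|u(\zeta)-u(\zeta')|\ge|t-t'|\,|e|-C|s-s'|-C$.
\end{proof}

We use positivity of intersections in dimension four in the following
form (\cite{McD,MW}; \cite{MS}, App.~E).
\begin{itemize}
\item[(P1)] Two connected properly embedded PH-curves either coincide or
meet at isolated points. An isolated intersection has positive index, so
it persists under $C^0$-small perturbations.
\item[(P2)] Double points and critical points of a simple PH-curve
contribute positively to its local self-intersection number. Hence a
simple $J$-curve that is a $C^\infty_{\rm loc}$-limit of injective
$J_k$-holomorphic immersions, where $J_k\to J$, is an injective
immersion.
\end{itemize}

An automorphism of $\C$ commuting with $\zeta\mapsto\zeta+i$ is a
translation. So the leaf of a cylindrical foliation through $p$ has a
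unique parametrization $u_p$ as a cylinder with $u_p(0)=p$. We have
\begin{equation}\label{act}
u_{u_p(\zeta)}=u_p(\zeta+\cdot),\qquad
u_{p+\gamma}=u_p+\gamma\quad(\gamma\in\Z^4).
\end{equation}

\begin{prop}\label{comp}
The map $(p,\zeta)\mapsto u_p(\zeta)$ is continuous. Every sequence of
cylindrical foliations for structures $J_{\lambda_k}$ has a subsequence
along which these maps converge, locally uniformly with all
$\zeta$-derivatives, to the map of a cylindrical foliation.
\end{prop}

\begin{proof}
Let $p_k\to p$ and $q_k\to p$. By Lemma \ref{est} we may assume that
$u^k_{p_k}\to u$ and $u^k_{q_k}\to u'$, where $u,u'$ are cylinders.

The map $u$ is proper, so it factors through a simple curve by a proper
holomorphic map $\psi:\C\to\Sigma$ (as for closed curves, \cite{MS},
\S2.5). The noncompact surface $\Sigma$ has finite fundamental group and
is not a disk. Hence $\Sigma=\C$ and $\psi$ is a polynomial. If
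$\deg\psi>1$, then $u$ identifies points that are arbitrarily far apart,
contrary to Lemma \ref{est}. So $u$ is simple, and by (P2) it is an
embedding. The same holds for $u'$.

We claim that $u=u'$. If the images agree, this follows from the
uniqueness of the parametrization. Otherwise, by (P1),
$u^k_{p_k}(\zeta_k)=u^k_{q_k}(\zeta_k')$ with $\zeta_k,\zeta_k'\to0$.
Then (\ref{act}) gives $u^k_{q_k}=u^k_{p_k}(\zeta_k-\zeta_k'+\cdot)$,
and again $u=u'$.

Therefore the maps $p\mapsto u_p$ of all cylindrical foliations form an
equicontinuous family, and the Arzel\`a--Ascoli theorem applies. The
identities (\ref{act}) pass to the limit, so the limit curves form a
$\Z^4$-invariant partition.
\end{proof}

\section{Transversal fibrations}\label{s2}

The leaves of a cylindrical foliation need not be graphs over the
$z_0$-plane. In this section we make them graphs over a curved
fibration, chosen continuously in terms of the foliation.

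Let $W=\R^4/(\Z e+\Z v_1+\Z v_2)$. The translation $\tau$ acts on $W$
with quotient $T^4$. Let $K=\{0\le x\le1\}\subset W$, let $\op{Gr}$ be
the Grassmannian of oriented planes in $\R^4$, and equip
$$
\cP=[0,1]\times C(K,\op{Gr})
$$
with the supremum metric $d$. We write its points as
$b=(\lambda_b,P_b)$.

Let $\cX\subset\cP$ consist of the pairs $(\lambda,P|_K)$, where $P$ is
the tangent field of a cylindrical foliation for $J_\lambda$. For
$a\in\cX$ we regard $P_a$ as a periodic field on $\R^4$. It determines
the foliation by Lemma \ref{smooth}. So by Proposition \ref{comp} the
set $\cX$ is compact, and the vector field $X_a(p)=\p_su_p(0)$ depends
continuously on $a$. By Lemma \ref{est} and Liouville's theorem all
$J_0$-cylinders are affine. Hence $b_0=(0,P_0)$ is the only point of
$\cX$ with $\lambda=0$.

\begin{dfn}
A {\em fibration\/} is a smooth submersion $z=\xi+i\eta:\R^4\to\C$ such
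that $z-z_0$ is $\Z^4$-periodic.
\end{dfn}

A fibration descends to bundles $W\to\R\times S^1$ and $T^4\to T^2$,
where $S^1=\R/\Z$. We identify $T^2$ with $\C/\Z[i]$.

\begin{lem}\label{fib}
There is a continuous map $b\mapsto z_b$, from a neighborhood of $\cX$
to the convex hull of finitely many fibrations, such that $z_b=z_0$ near
$b_0$ and $dz_a:P_a\to\C$ is an orientation preserving isomorphism for
all $a\in\cX$.
\end{lem}

\begin{proof}
We use averaging, as in Schwartzman's construction of cross-sections
\cite{Sc}. For $a\in\cX$ put
$$
\hat z_a(p)=\frac1S\int_0^S\!\!\int_0^1z_0(u_p(s+it))\,dt\,ds.
$$
The difference $\hat z_a-z_0$ is periodic and continuous. By Lemma
\ref{est}, if $S$ is large, the derivatives of $\hat z_a$ along the
leaves in the directions $X_a$ and $J_{\lambda_a}X_a$ form a pair
belonging to the compact convex set
$$
\{(\alpha,i)\,:\,\op{Re}\alpha\ge1/C,\ |\alpha|\le C\}\subset\C^2.
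$$
Let $\Omega$ be a convex open neighborhood of this set that consists of
positively oriented bases of $\C$.

By Lemma \ref{smooth} there is a smooth map $z$, with $z-z_0$ periodic,
such that $(dz(X_a),dz(J_{\lambda_a}X_a))\in\Omega$ everywhere. This
condition is open in $a$ and convex in $z$, and it makes $z$ a
submersion. Near $b_0$ we can take $z=z_0$. A finite partition of unity
on a neighborhood of $\cX$ finishes the proof.
\end{proof}

We shall use the theorem of Earle and Eells \cite{EE}: the identity
component $\op{Diff}_0(T^2)$ of the diffeomorphism group retracts by
deformation onto the translations.

\begin{lem}\label{triv}
For each fibration $z$ there is a map $w:T^4\to T^2$, homotopic to
$w_0$, such that $(z,w):T^4\to T^2\times T^2$ is a diffeomorphism. The
same $w$ serves for all nearby fibrations.
\end{lem}

\begin{proof}
By the homotopy exact sequence the fibers of $z$ are tori, and the
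monodromy acts trivially on their fundamental group. So the structure
group reduces to translations. A principal $T^2$-bundle over $T^2$ with
abelian fundamental group is trivial. The homotopy class of $w$ is
corrected by a linear automorphism. The last claim holds because
diffeomorphisms form an open set.
\end{proof}

{\bf The modified equation.}
The fibers of $z_b$ are not pseudoholomorphic, so the equation for
PH-sections degenerates at large slopes. We change it there.

Let $j$ be a complex structure on $\R^4$, let $Q$ be a $j$-invariant
plane and $V$ a plane transversal to $Q$. Then $V\simeq\R^4/Q$ inherits
a complex structure $j_V$. Planes transversal to $V$ are graphs of maps
$A=A'+A'':Q\to V$, where $A'$ is complex linear and $A''$ is antilinear.
Such a graph is $j$-invariant iff $Aj|_Q-j_VA=-ABA$, where $B:V\to Q$ is
the off-diagonal block of $j$. Thus near $Q$ the invariant planes are
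given by
$$
A''=R(A'),\qquad R(A')=O(|A'|^2),
$$
and $R=0$ if $V$ is $j$-invariant. Here we use the Hermitian norms
obtained by averaging the Euclidean ones.

Fix a cut-off function $\kappa$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Call a plane {\it admissible\/} if
\begin{equation}\label{adm}
A''=\kappa(|A'|/r)\,R(A').
\end{equation}
Let $2\gamma>0$ be a lower bound for the angles between $P_a$ and
$\op{Ker}dz_a$, $a\in\cX$. Choose $r$ so small that the right-hand side
of (\ref{adm}) is $\frac12$-Lipschitz in $A'$ whenever $j$ is a value of
some $J_\lambda$ and the angle between $Q$ and $V$ is at least $\gamma$.
Then there is $\ve>0$ such that, for all these triples, the planes
within $\ve$ of $Q$ have uniformly bounded slope, and such a plane is
admissible iff it is $j$-invariant.

Approximate the fields $X_a$ uniformly by smooth periodic fields and use
one more finite partition of unity. This gives smooth fields $\tilde
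X_b$, depending continuously on $b$ near $\cX$, and plane fields
$Q_b=\langle\tilde X_b,J_{\lambda_b}\tilde X_b\rangle$. We make $Q_a$ as
close to $P_a$ as we wish for $a\in\cX$, and we take $\tilde X_b=X_0$
near $b_0$. Since $\cX$ is compact, we can now fix $\delta>0$ with the
following properties, where $\cN$ is the open $2\delta$-neighborhood of
$\cX$ in $\cP$.
\begin{itemize}
\item[(D1)] The triples $(\lambda_b,z_b,Q_b)$, $b\in\cN$, have compact
closure $\cE$ in the $C^\infty$-topology. For $(\lambda,z,Q)\in\cE$ the
map $dz:Q\to\C$ preserves orientation, and the angle between $Q$ and
$\op{Ker}dz$ is at least $\gamma$.
\item[(D2)] If $a\in\cX$ and $d(a,b)\le\delta$, then every plane within
$\delta$ of $P_a$ is within $\ve$ of $Q_b$.
\item[(D3)] If also $d(a,b')\le\delta$, then the segment between $z_b$
and $z_{b'}$ consists of fibrations.
\end{itemize}

For a triple in $\cE$ we apply (\ref{adm}) at each point, with
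$j=J_\lambda$ and $V=\op{Ker}dz$. A local section of $z$ with admissible
tangent planes will be called a {\it solution}. This notion is
$\Z^4$-invariant.

Write a section as $w=f(z)$, using Lemma \ref{triv}. The map $A$ is
obtained from $Df$ by a translation and by orientation preserving
changes of bases. Hence any two admissible values of $Df$ at a point
satisfy $\det(D_1-D_2)\ge c|D_1-D_2|^2$ with a uniform $c>0$. So the
projection $Df\mapsto f_z$ is a bi-Lipschitz map of the admissible set,
which is a copy of $\C$, into $\C$. It is therefore onto, and solutions
are given by an equation
\begin{equation}\label{H}
f_{\bar z}=H(z,f,f_z).
\end{equation}
The function $H(z,w,p)$ is smooth, $\Z[i]$-periodic in $w$, real affine
in $p$ for large $|p|$, and for some $k<1$
\begin{equation}\label{Hb}
\begin{gathered}
|H(z,w,p)-H(z,w,p')|\le k|p-p'|,\\
|H(z,w,0)|\le C,\qquad |d_zH|+|d_wH|\le C(1+|p|).
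\end{gathered}
\end{equation}

\section{Caps and braids}\label{s3}

For a fibration $z=\xi+i\eta$ put $Y_z=\{\xi=0\}\subset W$ and
$F_z=\{z=0\}\subset Y_z$. We identify each level $\{\xi=m\}$, $m\in\Z$,
with $Y_z$ by means of $\tau^m$.

The torus $F_z$ has a parametrization $\iota_z:T^2\to F_z$ that depends
continuously on $z$. Namely, $\iota_z^{-1}$ is the harmonic map, for the
induced metric, that differs from $w_0$ by a function with zero mean. It
is affine in a uniformizing coordinate, so it is a diffeomorphism.

\begin{dfn}
A {\em rotation\/} of $Y_z$ is a smooth vector field $Z$ with
$d\eta(Z)=1$, whose flow $\phi_Z^y$ is $1$-periodic and whose orbits are
in the class $e$.
\end{dfn}

Take a triple in $\cE$, integers $m^-<m^+$ and rotations $Z^-,Z^+$. Call
$\{m^-\le\xi\le m^+\}\subset W$ the {\it core}. Complete its base to the
Riemann sphere $S^2=(\R\times S^1)\cup\{\pm\infty\}$ by two disks
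$D^\pm$. Attach the {\it caps\/} $D^\pm\times T^2$ to the core by the
maps $(y,w)\mapsto\phi^y_{Z^\pm}(\iota_z(w))$.

We obtain a torus bundle over $S^2$. A {\it solution of the capped
problem\/} is a section of class $W^{1,q}$ that is a solution on the
core and a holomorphic map $D^\pm\to T^2$ on the caps. Here $q>2$ is
close to $2$, as in appendix \ref{A}. Note that each orbit of $Z^\pm$
bounds a constant section of the cap.

\begin{prop}\label{cap}
Exactly one solution of the capped problem passes through each point. It
depends continuously on the point, on the triple in $\cE$ and on
$Z^\pm$; over the open core this holds in the $C^\infty_{\rm
loc}$-topology.
\end{prop}

\begin{proof}
In the coordinate $w$ of Lemma \ref{triv} the gluing maps are loops in
$\op{Diff}_0(T^2)$ with contractible orbits. By \cite{EE} these loops
are contractible. So $w$ extends over the caps, and we can make it equal
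to the product coordinate near $\pm\infty$. The extension can be chosen
continuously for nearby data.

Sections lift to maps $f:S^2\to\C$. In the coordinate $e^{2\pi z}$,
which we call $z$ for the rest of the proof, the problem again has the
form (\ref{H}). Now $H$ has compact support in $z$ and is only piecewise
smooth in $z$, but the other bounds in (\ref{Hb}) hold.

Let $T$ and $\Pi$ be the Cauchy and Beurling transforms. For a
continuous function $f$ the equation $\varphi=H(z,f,\Pi\varphi)$ has a
unique solution $\varphi_f\in L^q$, by the contraction principle. It
depends continuously on $f$ and $H$, and its norm is bounded
independently of $f$. Given a point $(z_1,w_1)$, the map
$$
f\mapsto w_1+T\varphi_f-(T\varphi_f)(z_1)
$$
is continuous and compact on $C^0(S^2)$. Schauder's theorem gives a
solution through this point.

The difference $g$ of any lifts of two solutions satisfies
$|g_{\bar z}|\le k|g_z|+h|g|$ with a compactly supported $h\in L^q$. By
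(B2) of appendix \ref{A} we have $g=e^{g_0}F\circ\chi$, where $F$ is
holomorphic on $S^2$ and hence constant. So $g$ vanishes identically or
nowhere. This proves uniqueness. Continuity follows from uniqueness, the
uniform $W^{1,q}$-bound and Lemma \ref{reg}(a).
\end{proof}

Thus the solutions foliate the capped bundle, and over the open core the
tangent plane field is continuous. Next we arrange that a cap is
determined by finitely many loops.

\begin{dfn}
An {\em $n$-braid\/} in $Y_z$ is an ordered collection of $n$ disjoint
smooth sections of $\eta:Y_z\to S^1$. It is {\em trivial\/} if it
consists of orbits of one rotation. The space of trivial $n$-braids,
with the $C^\infty$-topology, is denoted by $\cB_z$.
\end{dfn}

\begin{lem}\label{braid}
Let $n\ge1$ and let $z$ run over the fibrations occurring in $\cE$. The
pairs $(z,\beta)$ with $\beta\in\cB_z$ form an open and closed subset of
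the space of all pairs of a fibration and an $n$-braid. There is a
rotation $Z(z,\beta)$, depending continuously on $(z,\beta)$, that has
the strands of $\beta\in\cB_z$ among its orbits.
\end{lem}

\begin{proof}
Near a given pair $(z_1,\beta_1)$ identify all $Y_z$ with $S^1\times
T^2$ by Lemma \ref{triv}. Translating small neighborhoods of the strands
along the fibers, with a cut-off, we get fiber preserving
diffeomorphisms that take $\beta_1$ to the nearby braids $\beta$ and
depend continuously on $\beta$. They take rotations to rotations. This
proves the first claim. It also shows that the triples $(z,\beta,Z)$,
where $\beta$ consists of orbits of $Z$, form a locally trivial bundle
over the space of pairs.

Fix $Z_1$ in a fiber of this bundle. The correspondence
$Z\mapsto(\phi_{Z_1}^y)^{-1}\phi_Z^y|_{F_z}$ identifies the fiber with
the space of smooth based loops in the group $G_n$ of diffeomorphisms of
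$T^2$ fixing $n$ points. The components of $G_1$ are contractible by
\cite{EE}. Configuration spaces of the punctured torus are aspherical,
so the evaluation fibration gives $\pi_l(G_n)=0$ for all $l\ge1$.

Hence the fiber is a weakly contractible metrizable Fr\'echet manifold,
and so it is contractible \cite{P}. A locally trivial bundle with
contractible fiber over a metrizable base has a section \cite{Do}.
\end{proof}

\section{The fixed point problem}\label{s4}

Fix an integer $N\ge2$ such that $K\subset\{|\xi_b|\le N-1\}$ for all
$b\in\cN$, where $z_b=\xi_b+i\eta_b$. Fix also a dense sequence of
distinct points $w_1,w_2,\ldots\in T^2$. For $n\ge1$ the space of
{\it states\/} is
$$
\cS_n=\{\sigma=(b,\beta^-,\beta^+)\,:\,
b\in\cN,\ \beta^\pm\in\cB_{z_b}\}.
$$
It is metrizable. Locally it is the product of an open subset of $\cP$
and an open subset of a Fr\'echet space. So it is an absolute
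neighborhood retract (ANR).

To a state $\sigma$ we associate the capped problem for the triple
$(\lambda_b,z_b,Q_b)$, with $m^\pm=\pm N$ and $Z^\pm=Z(z_b,\beta^\pm)$.
Let $\cF_\sigma$ be its foliation and $P_\sigma$ the tangent plane
field. The leaves $L_1,\dots,L_n$ through the points
$\iota_{z_b}(w_1),\dots,\iota_{z_b}(w_n)$ are called {\it marked}.

The marked leaves cut out braids $r^\pm(\sigma)$ on the levels
$\xi_b=\pm(N-1)$, one period away from the caps. These braids are
trivial. Indeed, the strands extend disjointly over a disk in $S^2$, so
in the coordinate $w$ the braid is homotopic to a constant one, and
Lemma \ref{braid} applies.

\begin{dfn}
A state is {\em balanced\/} if $\beta^-=r^-(\sigma)$ and
$\beta^+=r^+(\sigma)$.
\end{dfn}

The following observation is the reason for the whole construction.

\begin{lem}\label{key}
For a balanced state and any $j,l\le n$, the curves $L_j$ and
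$\tau^{-1}L_l$ are disjoint or equal over $-N\le\xi_b\le N-1$.
\end{lem}

\begin{proof}
Consider the shorter capped problem with $m^-=-N$, $m^+=N-1$ and the
same rotations $Z^\pm$.

The leaf $L_j$ already extends over the left cap. On the level $N-1$ it
is a strand of $r^+(\sigma)=\beta^+$, so it extends over the right cap
by a constant. Likewise $\tau^{-1}L_l$ is a solution on the shorter
core, because the equation is periodic, and it already extends over the
right cap. On the level $-N$ it is a strand of $r^-(\sigma)=\beta^-$, so
it extends over the left cap by a constant.

Thus both curves solve the shorter problem, and we apply Proposition
\ref{cap}.
\end{proof}

\begin{prop}\label{lim}
Let $\sigma_n\in\cS_n$ be balanced states for a sequence $n\to\infty$.
Suppose that the slopes of the leaves of $\cF_{\sigma_n}$ over
$|\xi_b|\le N-\frac12$ are uniformly bounded. Then along a subsequence
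the triples $(\lambda_b,z_b,Q_b)$ converge, and $\cF_{\sigma_n}$
converges on the open core to the restriction of a $\tau$-invariant
foliation of $W$. The leaves of this foliation are solutions over
$\R\times S^1$ with bounded slopes. The plane fields converge locally
uniformly on the open core.
\end{prop}

\begin{proof}
By (D1) we may assume that the triples converge, so we can use one
coordinate $w$ for all of them.

The curve $\tau^{-1}L_1$ has bounded slope over $[-N,N-\frac32]$. By
Lemmas \ref{key} and \ref{reg}(b), the derivatives of $L_1$ are bounded
over compact subsets of $(-N,N-\frac32)$. Comparison with $\tau L_1$
gives the same over $(-N+\frac32,N)$. All other leaves are disjoint from
$L_1$. So by Lemma \ref{reg}(b) the leaves of all $\cF_{\sigma_n}$ are
bounded in $C^\infty_{\rm loc}$ over the open core.

By Lemma \ref{reg}(c), two limits of leaves taken along the same
subsequence are disjoint or equal. A diagonal argument over a dense set
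of points now gives a subsequence along which the leaves through any
convergent sequence of points converge. The limits foliate the open
core, and the plane fields converge locally uniformly.

The sequence $w_j$ is dense, so every limit leaf is a limit of marked
leaves. By Lemmas \ref{key} and \ref{reg}(c), for any limit leaves
$L,L'$ the curves $L$ and $\tau^{-1}L'$ are disjoint or equal over
$(-N,N-1)$. Hence the limit foliation coincides there with its shift,
and it extends periodically to $W$.
\end{proof}

We now turn the balance condition into a fixed point equation, which
also makes $b$ agree with the foliation. For
$(\lambda,\sigma)\in[0,1]\times\cS_n$ put
$$
\mu(\lambda,\sigma)=\min_{a\in\cX}\ \max\Bigl\{d(a,b),\
|\lambda-\lambda_a|,\
\sup_{|\xi_b|\le N-1/2}\op{dist}(P_\sigma,P_a)\Bigr\}.
$$
This function is continuous by Proposition \ref{cap}. If
$\mu(\lambda,\sigma)\le\delta$, then
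$$
b'=(\lambda,P_\sigma|_K)
$$
lies within $\delta$ of the minimizing point $a$. In particular
$b'\in\cN$.

By (D3) the maps $z^\theta=z_b+\theta(z_{b'}-z_b)$, $0\le\theta\le1$,
are fibrations. Let $\psi$ be the time-one map of the time-dependent
vector field that is orthogonal to the fibers of $z^\theta$ and projects
to $z_b-z_{b'}$. Then $z_{b'}\circ\psi=z_b$, so $\psi$ takes $\cB_{z_b}$
to $\cB_{z_{b'}}$. If $z_{b'}=z_b$, then $\psi$ is the identity. On the
set $\{\mu\le\delta\}$ define
$$
\Phi_\lambda(\sigma)=
\bigl(b',\,\psi(r^-(\sigma)),\,\psi(r^+(\sigma))\bigr)\in\cS_n.
$$
The fixed points of $\Phi_\lambda$ are exactly the balanced states with
$b=(\lambda,P_\sigma|_K)$.

\begin{lem}\label{cpt}
For each $n$ the map $\Phi:\{\mu\le\delta\}\to\cS_n$ is continuous and
has relatively compact image.
\end{lem}

\begin{proof}
Continuity follows from Proposition \ref{cap}. Take a sequence in
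$\{\mu\le\delta\}$. We may assume that its triples converge in $\cE$.

By (D2) the slopes of the leaves over $|\xi_b|\le N-\frac12$ are
bounded. By Lemma \ref{reg}(a,c), as in the previous proof, a
subsequence of the foliations converges over $|\xi_b|<N-\frac12$. So the
points $b'$ converge. Their limit is within $\delta$ of $\cX$ and hence
lies in $\cN$.

The marked leaves converge in $C^\infty_{\rm loc}$. Their limits are
distinct over $z=0$, so they are disjoint by Lemma \ref{reg}(c). Thus
the braids converge, and their limits are trivial by Lemma \ref{braid}.
\end{proof}

\begin{prop}\label{apr}
Let $\Phi_{\lambda_n}(\sigma_n)=\sigma_n\in\cS_n$ for a sequence
$n\to\infty$. Then $\mu(\lambda_n,\sigma_n)\to0$.
\end{prop}

\begin{proof}
By (D2), Proposition \ref{lim} applies to every subsequence. It gives a
limit value $\lambda$ and a periodic foliation with plane field $P$. On
$K$, and hence everywhere, $P$ is within $\ve$ of the limit field $Q$.
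So the leaves are $J_\lambda$-holomorphic. Their lifts to $\R^4$ form a
$\Z^4$-invariant partition into graphs over the $z$-plane, and each
graph is invariant under $e$.

The slopes are bounded. Therefore $z$ maps the quotient of a leaf by $e$
onto $\R\times S^1$ by a bi-Lipschitz, hence quasiconformal, map. So
this quotient is biholomorphic to $\C/i\Z$. A quasiconformal
homeomorphism between flat cylinders distorts the axial coordinate at
most linearly, whence $|\xi|\le C(1+|s|)$ for the uniformizing
parametrization. Energy is comparable to area, so it grows at most
linearly.

Thus the leaves are $J_\lambda$-cylinders and $a=(\lambda,P|_K)\in\cX$.
All three quantities in the definition of $\mu$ tend to zero for this
$a$.
\end{proof}

We use the fixed point index for ANRs (\cite{GD}, \S12). It is defined
for a locally compact map $G$ from an open subset of an ANR to this ANR,
provided that the fixed point set of $G$ is compact. It has the
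following properties.
\begin{itemize}
\item It depends only on the germ of $G$ along the fixed point set, and
it vanishes if this set is empty.
\item It equals $1$ for a constant map of the whole space.
\item It is invariant under locally compact homotopies, defined on an
open subset of the product with an interval, whose total fixed point set
is compact.
\item It is the same for $G_1G_2$ and $G_2G_1$, if one of the factors is
locally compact.
\end{itemize}
By Lemma \ref{cpt} the fixed point set of $\Phi$ in $\{\mu\le\delta\}$
is compact. By Proposition \ref{apr} it lies in the open set
$\{\mu<\delta\}$ when $n$ is large. We conclude:

\begin{cor}\label{inv}
For large $n$ the index of $\Phi_\lambda$ on
$\{\sigma:\mu(\lambda,\sigma)<\delta\}$ is defined and does not depend
on $\lambda$.\qed
\end{cor}

\section{The index for the constant structure}\label{s5}

Let $\cN_0\subset\cN$ be a neighborhood of $b_0$ on which $z_b=z_0$,
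$Q_b=P_0$ and $J_{\lambda_b}=J_0$. For $b\in\cN_0$ the fibers are
$J_0$-invariant, so $R=0$. The equation on the core says that the
coordinate $f=w_0-xv$ of a section is a holomorphic function of $x+iy$.

For $M\ge1$ we consider, with the same caps, the periodic equation
stating that $f$ is holomorphic in $\zeta=Mx+iy$. Proposition \ref{cap}
and Lemma \ref{key} apply to it without change. Put
$\cB=\cB_{z_0}\times\cB_{z_0}$, and let $\Psi_M:\cB\to\cB$ take
$(\beta^-,\beta^+)$ to the braids $(r^-,r^+)$ cut out by the marked
leaves. Let $\Psi_\infty$ be the constant map whose value is cut out by
the sections $f=w_j$.

\begin{lem}\label{lin}
The homotopy $\Psi:[1,\infty]\times\cB\to\cB$ is continuous and locally
compact, and its fixed point set is compact. At a fixed point of
$\Psi_M$ all leaves satisfy
\begin{equation}\label{dec}
|df/d\zeta|\le Ce^{-\pi M/2}\quad\text{for }|x|\le N-\tfrac12,
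\end{equation}
with $C$ independent of $n$ and $M$.
\end{lem}

\begin{proof}
Suppose that (\ref{dec}) holds, with some constant, for a family of
capped problems. If $M$ stays bounded, the corresponding values of
$\Psi$ form a relatively compact set, as in Lemma \ref{cpt}. If
$M\to\infty$, they converge to the value of $\Psi_\infty$. So it
suffices to prove (\ref{dec}) in two cases: locally uniformly on $\cB$,
and uniformly at the fixed points.

On the core expand $f=\sum a_le^{2\pi l\zeta}$. Extend the coordinate
$w_0-xv$ over the caps, so that $f$ becomes a map $S^2\to\C$ and
$\int_{S^2}\det Df=0$. By (\ref{Hb}) the integral over the caps is at
least $-C$. Here $C$ does not depend on $M$ and is locally uniform on
$\cB$. Hence the Dirichlet integral of $f$ over the core is at most $C$.
This gives $|l||a_l|^2\le Ce^{-4\pi|l|MN}$ and proves (\ref{dec}) in the
first case.

Now consider a fixed point, and let $f_1$ describe $L_1$. By Lemma
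\ref{key} the function
$$
g(\zeta)=f_1(\zeta+M)-f_1(\zeta)+v,\qquad -N<x<N-1,
$$
is constant or omits $\Z[i]$. By Bloch's theorem $|g'|\le C$ for
$-N+\frac14\le x\le N-\frac54$, with an absolute constant. The
nonconstant Fourier coefficients of $g$ are $a_l(e^{2\pi lM}-1)$, where
$a_l$ are those of $f_1$. Using the right end of this interval for $l>0$
and the left end for $l<0$, we get
$$
|l\,a_l|\le Ce^{-2\pi|l|M(N-1/4)}.
$$
For any other leaf the function $f-f_1$ omits $\Z[i]$ on $|x|<N$, so its
coefficients satisfy the same bound. Summation gives (\ref{dec}).
\end{proof}

\begin{prop}\label{one}
For large $n$ the index of $\Phi_0$ equals $1$.
\end{prop}

\begin{proof}
By Lemma \ref{lin} the index of $\Psi_1$ on $\cB$ equals that of
$\Psi_\infty$, which is $1$. For $\beta\in\cB$ let $P_\beta$ be the
plane field of the state $(b_0,\beta)$, and put
$$
G(\beta)=\bigl((0,P_\beta|_K),\Psi_1(\beta)\bigr).
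$$
On the open set where $(0,P_\beta|_K)\in\cN_0$, this is a locally
compact map to $\cN_0\times\cB\subset\cS_n$. Let
$\pi:\cN_0\times\cB\to\cB$ be the projection. Then $\pi G=\Psi_1$, and
$G\pi=\Phi_0$ wherever both are defined. It remains to check that the
fixed point sets correspond when $n$ is large.

By Proposition \ref{apr} the fixed points of $\Phi_0$ have $b$ close to
$b_0$, because $b_0$ is the only point of $\cX$ with $\lambda=0$. So
they are fixed points of $G\pi$.

Conversely, let $\beta_n$ be fixed points of $\Psi_1$, $n\to\infty$. By
(\ref{dec}), Proposition \ref{lim} applies to the states
$(b_0,\beta_n)$. The limit leaves are holomorphic functions on
$\R\times S^1$ with bounded derivative, so they are constants. Hence
$P_{\beta_n}\to P_0$ uniformly on $|x|\le N-\frac12$. For large $n$ it
follows that $G(\beta_n)$ lies in $\cN_0\times\cB$ and is a fixed point
of $\Phi_0$ with $\mu<\delta$.

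Commutativity of the index now gives the claim.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{main}]
By Corollary \ref{inv} and Proposition \ref{one}, the map $\Phi_1$ has a
fixed point $\sigma_n\in\cS_n$ for all large $n$. By Proposition
\ref{apr} we have $\mu(1,\sigma_n)\to0$. So the compact set $\cX$
contains a point with $\lambda=1$, that is, $J$ has a cylindrical
foliation. Its leaves are properly embedded by Lemma \ref{est}. By
Proposition \ref{comp} and (\ref{act}), they are the orbits of the
continuous action $(\zeta,p)\mapsto u_p(\zeta)$.
\end{proof}

\section{Regularity and the Kobayashi pseudodistance}\label{s6}

The next statement completes the proof of Theorem \ref{main}.

\begin{prop}
For every $a\in\cX$ the plane field $P_a$ is Lipschitz.
\end{prop}

\begin{proof}
The leaves are complete and uniformly transversal to the fibers of
$z_a$. So they are graphs $w=f(z)$ of maps $f:\R\times S^1\to\C$ with
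bounded slopes. By (D2) they solve (\ref{H}).

Let $g$ be the difference of two distinct such maps. Its winding number
along $S^1$ depends continuously on the pair and vanishes for lattice
translates. The space of pairs is connected, so $G=\log g$ is single
valued. By (\ref{Hb})
\begin{equation}\label{log}
G_{\bar z}=\nu G_z+h,\qquad|\nu|\le k,\quad|h|\le C.
\end{equation}

We first find one solution of (\ref{log}) with controlled growth. Cut
off $\nu$ and $h$ outside $|\xi|\le l$, and let $G_l$ solve the
resulting equation on $S^2$, with $G_l(0)=0$. We have
$|DG_l|^2\le C\det DG_l+C$. By Stokes' formula and Wirtinger's
inequality, the energy $A(r)$ of $G_l$ over $|\xi-\xi_0|\le r$ satisfies
(\ref{growth}). It is bounded in $r$, so $A(1)\le C$ as in Lemma
\ref{est}. By (B1) a subsequence of $G_l$ converges to a solution $G_0$
of (\ref{log}) whose oscillation on every annulus of length one is at
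most $C$.

Now $G-G_0=F\circ\chi$, where $\chi$ is a quasiconformal homeomorphism
of the cylinder and $F$ is holomorphic. Since $g$ and $G_0$ grow at most
linearly, $\op{Re}F$ is bounded above by a linear function of $|\xi|$.
So $F$ is constant.

Thus $|g|$ varies at most by a fixed factor on annuli of length one. The
function $g$ solves a homogeneous linear elliptic equation whose
coefficients are bounded in $C^\infty$, whence $|Dg|\le C|g|$. This
means that $P_a$ is Lipschitz along the fibers. Along the leaves it is
smooth with uniform bounds.
\end{proof}

The Kobayashi pseudodistance of an almost complex manifold is the
largest pseudodistance for which PH-maps from the Poincar\'e disk do not
increase distances \cite{KO}. It vanishes along entire curves. Bangert's
theorem says that on a tame torus it is degenerate. In dimension four we
get more.

\begin{cor}
Let $J$ be tamed by a constant symplectic form on $T^4$. Then the
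Kobayashi pseudodistances of $(T^4,J)$ and of $(\R^4,J)$ vanish
identically.
\end{cor}

\begin{proof}
Take cylindrical foliations $\cF$ and $\cF'$ for the classes $e$ and
$v_1$. Let $L$ and $L'$ be their leaves through $p\in\R^4$. If $L=L'$,
this leaf is invariant under $e$ and $v_1$, and it descends to a PH-torus
of area $|\omega(e,v_1)|=0$. This is impossible.

So by (P1) the leaves of $\cF$ through all points near $p$ meet $L'$.
Hence all these points are at pseudodistance zero from $p$. The claim
follows because $\R^4$ is connected.
\end{proof}

\begin{rk}
The constants in Lemma \ref{est} depend on $e$. If the areas of the
leaves in unit balls were bounded independently of $e$, one could hope
to pass to the limit and obtain foliations in irrational directions as
well. We have not proved such a bound.
\end{rk}

\appendix
\section{Beltrami equations}\label{A}

Let $k<1$, and take $q>2$ so close to $2$ that the Beurling transform
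satisfies $k\|\Pi\|_{L^q}<1$. Let $D$ be a disk, $g\in W^{1,q}_{\rm
loc}(D)$ and $h\in L^q(D)$. The following facts are classical, see
\cite{AIM}, Ch.~5 and Ch.~8.
\begin{itemize}
\item[(B1)] If $|g_{\bar z}|\le k|g_z|+h$, then $g=g_0+F\circ\chi$.
Moreover, on smaller disks $\|Dg\|_{L^q}$ is bounded in terms of
$\|h\|_{L^q}$ and $\|g-\op{const}\|_{L^2}$.
\item[(B2)] If $|g_{\bar z}|\le k|g_z|+h|g|$, then
$g=e^{g_0}F\circ\chi$. The same holds on $S^2$ if $g$ is holomorphic
near infinity.
\end{itemize}
Here $F$ is holomorphic, and $\sup|g_0|$ is bounded in terms of
$\|h\|_{L^q}$. The map $\chi$ is a $\frac{1+k}{1-k}$-quasiconformal
homeomorphism of the domain. For a disk it fixes the center, so that
$\chi$ and $\chi^{-1}$ are uniformly H\"older.

\begin{lem}\label{reg}
Consider solutions of equations (\ref{H}) over a connected domain, where
$H$ ranges over a compact family as in \S\ref{s2}.
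\begin{itemize}
\item[\rm(a)] Solutions of bounded oscillation have locally bounded
derivatives of all orders.
\item[\rm(b)] If $f_0$ is a solution of bounded slope, then the
solutions disjoint from it, as maps to $T^2$, have locally bounded
derivatives of all orders.
\item[\rm(c)] Let $f_n\to f$ and $f'_n\to f'$ in $C^1_{\rm loc}$, where
$f_n,f_n'$ solve the same equation and are disjoint or equal. Then
$f,f'$ are disjoint or equal.
\end{itemize}
\end{lem}

\begin{proof}
(a) By (B1) the solution is locally bounded in $W^{1,q}$, hence in a
H\"older norm. The function $H$ is the sum of an $\R$-linear function of
$p$, of norm at most $k$, and a bounded function. So $f$ solves a linear
elliptic system with continuous coefficients and bounded right-hand
side, and $Df$ is locally bounded in every $L^l$, $l<\infty$.

The difference quotients $g$ of $f$ satisfy
$$
|g_{\bar z}|\le k|g_z|+C(1+|Df|)(1+|g|).
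$$
By (B1), $f$ is locally bounded in $W^{2,q}$, so $Df$ is H\"older.
Schauder's estimates do the rest.

(b) The difference $g=f-f_0$ omits $\Z[i]$. Since $H$ is periodic in
$w$, we have $|g_{\bar z}|\le k|g_z|+C(1+|Df_0|)$. On a disk write
$g=g_0+F\circ\chi$. If $F$ mapped a subdomain biholomorphically onto a
disk of radius greater than $\sup|g_0|+1$, then by a degree argument $g$
would take a value in $\Z[i]$. So by Bloch's theorem $F'$ is locally
bounded. Hence $f$ has locally bounded oscillation, and (a) applies.

(c) By (B2), a difference of lifts of $f$ and $f'$ either vanishes
identically or has isolated zeros of positive index. Such a zero would
persist for $f_n-f_n'$ and force $f_n=f_n'$.
\end{proof}

\section{Smoothing of functions along the leaves}\label{B}

For laminations by holomorphic curves in $\C^2$, results of the
following kind are due to Dujardin \cite{Du} and to Forn\ae ss, Wang and
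Wold \cite{FWW}.

\begin{lem}\label{smooth}
Let $P$ be the tangent field of a cylindrical foliation. Let $\varphi$
be a continuous function on $T^4$ that is $C^1$ along the leaves, with
continuous leafwise differential. Then there are smooth functions
$\varphi_m$ such that $\varphi_m\to\varphi$ and
$d\varphi_m|_P\to d\varphi|_P$ uniformly. Moreover, every $C^1$-curve in
$\R^4$ tangent to $P$ lies in a leaf.
\end{lem}

\begin{proof}
Both claims are local. Near a point choose linear coordinates $(z,w)$ in
which $J$ is standard and $P$ is horizontal at this point. By Lemma
\ref{est} and Proposition \ref{comp}, the nearby pieces of leaves are
disjoint graphs $w=f_c(z)$ over a fixed disk, where $f_c(0)=c$. They
have small slopes and uniform $C^\infty$-bounds.

The difference $g$ of two of them satisfies
$|g_{\bar z}|\le k|g_z|+C|g|$. Apply (B1) to $\log g$. The function
$\op{Re}F$ is bounded above, so by Harnack's inequality, for every
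$\theta<1$,
$$
|g(z')|\le C|g(z)|^\theta
$$
for $z,z'$ in a sufficiently small disk. Interpolation with the
$C^\infty$-bounds gives the same estimate for $Dg$, with a slightly
smaller exponent. Hence in a small neighborhood both $P$ and the leaf
coordinate $c=c(z,w)$ are H\"older with exponent $\theta=9/10$.

Let $c_\rho$ be the mollification of $c$ at the scale $\rho$, and let
$X\in P(p)$ be a unit vector. If $|p'-p|\le\rho$ and $0<l\le\rho$, then
$p'+lX$ is within $Cl\rho^\theta$ of the graph through $p'$. Therefore
$$
|c_\rho(p+lX)-c_\rho(p)|\le C(l\rho^\theta)^\theta.
$$
The second derivatives of $c_\rho$ are $O(\rho^{\theta-2})$. Taking
$l=\rho^{3/2}$ we obtain
$$
|dc_\rho(X)|\le C\bigl(l^{\theta-1}\rho^{\theta^2}+
l\rho^{\theta-2}\bigr)\le C\rho^{2/5}.
$$
So $c_\rho\to c$ and $dc_\rho|_P\to0$ uniformly. In particular $c$ is
constant on curves tangent to $P$, which is the second claim.

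In the coordinates $(z,c)$ the function $\varphi$ and its
$z$-derivatives are continuous. Approximate them uniformly by a smooth
function of $(z,c)$ and its $z$-derivatives. Then substitute $c_\rho$
for $c$, with $\rho$ small, and patch the results by a partition of
unity.
\end{proof}

\end{document}
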